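\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[textwidth=15cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[On Picard numbers]{On Picard numbers, good reduction and algebraic cycles on hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

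\begin{abstract}
The Picard number of a smooth complex surface of degree $d$ in $\Pb^3$ is at most the Hodge number $h^{1,1}\sim\frac23d^3$, while the known examples reach only a multiple of $d^2$. It is an old problem to decide how much of this gap is real.

We prove that the cubic order does not occur among surfaces with good reduction at a fixed odd prime $p$. Their Picard number is $O(d^{3-\delta/\log p})$, where $\delta>0$ and the implied constant are absolute. Moreover, none of them attains the Hodge bound once $d>3p$.

The proof reads Chern classes as linear forms on a space of polynomials and shows that their syzygies are stable under Frobenius. This viewpoint also gives a power saving for the algebraic cycles of middle dimension on hypersurfaces of any even dimension.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the size of the \textit{Picard number} $\rho(X)$ of a smooth surface $X\subset\Pb^3$ of degree $d$ in characteristic zero. Throughout, $\rho(X)$ is computed over an algebraically closed field. For $d\ge4$ a very general surface has $\rho=1$, by the theorem of \textsc{M.\ Noether} and \textsc{S.\ Lefschetz}. At the other end, Hodge theory gives
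\begin{equation}\label{eq:hodge}
\rho(X)\le h^{1,1}(X)=\tfrac13(2d^3-6d^2+7d).
\end{equation}

Equality is rare. It holds for the Fermat surfaces of degrees $4$ and $6$, and \textsc{M.\ Sch\"utt} \cite{Sc} reached the value $45$ for a quintic by allowing rational double points. The paper of \textsc{A.\ Beauville} \cite{Be} discusses how few surfaces with $\rho=h^{1,1}$ are known. In large degree the examples are far below \eqref{eq:hodge}. For instance, the Fermat surface of degree prime to $6$ has $\rho=3(d-1)(d-2)+1$; see \textsc{N.\ Aoki} and \textsc{T.\ Shioda} \cite{AS}.

Two questions arise: \textit{Can the Picard number be of order $d^3$? Can equality hold in \eqref{eq:hodge} for large $d$?} To our knowledge, \eqref{eq:hodge} is the best general upper bound in large degree, and no better order of magnitude was known under an assumption of good reduction.

\subsection{Main results}

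We answer both questions in the negative for surfaces with good reduction at a given odd prime. Without such a hypothesis they remain open.

Let $k=\overline{\F}_p$, and let $W$ be the ring of Witt vectors of $k$. We say that a hypersurface has \emph{good reduction at $p$} if it is defined by a form $F$ with coefficients in $W$ whose reduction modulo $p$ defines a smooth hypersurface. This covers every hypersurface over a number field with smooth reduction at some unramified prime above $p$.

\begin{thm}\label{thm:main}
There are absolute constants $C,\delta>0$ such that, if $X\subset\Pb^3$ is a surface of degree $d$ with good reduction at an odd prime $p$, then
\[
\rho(X)\le C\,d^{\,3-\delta/\log p}.
\]
\end{thm}

The prime may grow with the degree: we get $\rho(X)=o(d^3)$ as soon as $p=d^{o(1)}$. Taking logarithms gives the following reading.

\begin{cor}
For each $\varepsilon>0$ there is $c>0$ such that a smooth surface of degree $d$ over $\Q$ with $\rho\ge\varepsilon d^3$ has bad reduction at every odd prime $p<d^{\,c}$.
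\end{cor}

The usual way of bounding $\rho(X)$ with a prime is to bound the Picard number of the reduction \cite{vL,AKR}. That cannot prove Theorem~\ref{thm:main}. Indeed, the Fermat surface of degree $p^a+1$ in characteristic $p$ has $\rho=b_2\sim d^3$, see \cite{SK}, and the theorem applies to all of its lifts to $W$. What we use is that the line bundles lift along with the surface. For individual surfaces, this obstruction was turned into an algorithm by \textsc{E.\ Costa} and \textsc{E.\,C.\ Sert\"oz} \cite{CS}.

\subsection{Surfaces with maximal Picard number}

For the second question we have an explicit answer, which is meaningful in small degree.

\begin{thm}\label{thm:max}
If $X\subset\Pb^3$ has good reduction at an odd prime $p$ and has degree $d>3p$, then $\rho(X)<h^{1,1}(X)$.
\end{thm}

For example, no surface of degree at least $10$ with good reduction at $3$ has maximal Picard number.

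\subsection{Cycles of higher dimension}

For a smooth hypersurface $X\subset\Pb^{2m+1}$, let $\rho_m(X)$ be the dimension of the subspace of $H^{2m}(X,\Q)$ spanned by algebraic cycles. The Hodge bound $h^{m,m}$ is now of order $d^{2m+1}$.

\begin{thm}\label{thm:cycles}
For each $m\ge1$ there are $C_m,\delta_m>0$ such that, if $X\subset\Pb^{2m+1}$ is a hypersurface of degree $d$ with good reduction at a prime $p\ge m+2$, then
\[
\rho_m(X)\le C_m\,d^{\,2m+1-\delta_m/\log p}.
\]
\end{thm}

Theorem~\ref{thm:main} is the case $m=1$. We prove it separately, since for surfaces an elementary computation replaces $p$-adic cohomology.

\subsection{Methods and constants}

Attaching to a Hodge class a linear form on a space of polynomials goes back to \textsc{P.\ Griffiths} \cite{Gri}. The Hilbert function of a single such form is a standard tool for Noether--Lefschetz loci, as in the work of \textsc{C.\ Voisin} \cite{Vo} and \textsc{A.\ Otwinowska} \cite{Ot}. We study the relations among all the algebraic classes at once. To act on these relations we use the local lifts of Frobenius of \textsc{P.\ Deligne} and \textsc{L.\ Illusie} \cite{DI}. In higher dimension we use Dwork's expansion of the Cartier operator, in the normalization of \textsc{F.\ Beukers} and \textsc{M.\ Vlasenko} \cite{BV}. The main algebraic input is the restriction theorem of \textsc{M.\ Green} \cite{Gr}.

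All constants are effective. The exponents $\delta,\delta_m$ are very small, and we have not tried to optimize them. Our arguments do not cover ramified primes or the prime $2$.

\section{Reformulations and reductions}

\subsection{An algebraic statement}

Let $S=k[x_1,\dots,x_v]$ with $v\ge2$, and let $S_n$ be the space of forms of degree $n$. The ring $S$ acts on the dual spaces $S_n^*$ by $(wu)(s)=u(ws)$.

Fix integers $d,\sigma$ and a homogeneous ideal $I\subset S$ which is generated in degrees at most $d$ and has no zeros in $\Pb^{v-1}$. Then $I$ contains a regular sequence of $v$ forms of degree $d$, so
\begin{equation}\label{eq:socle}
S_n\subset I\qquad\text{for } n>v(d-1).
\end{equation}
For $e\in\Z$ put
\[
R_e=(S/I)_{\sigma-e}^*\subset S_{\sigma-e}^*.
\]
The sum of the $R_e$ is a graded $S$-module.

\begin{defn}
A family $c_1,\dots,c_r\in R_0$ is \emph{Frobenius-closed} if, for all $e\ge1$ and all $w_1,\dots,w_r\in S_e$,
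\[
\sum_iw_ic_i=0\quad\Longrightarrow\quad\sum_iw_i^pc_i=0.
\]
\end{defn}

A subfamily of such a family is again Frobenius-closed.

\begin{prop}\label{prop:alg}
Suppose that $\frac32d\le\sigma\le vd$. Then a linearly independent Frobenius-closed family has at most $C'd^{\,v-1-\delta'/\log p}$ members, where $C',\delta'>0$ depend only on $v$.
\end{prop}

\subsection{Reductions}

For a hypersurface $F=0$ in $\Pb^{2m+1}$ with good reduction, we always take
\begin{equation}\label{eq:data}
v=2m+2,\qquad \sigma=(m+1)(d-2),\qquad I=(F,\partial_1F,\dots,\partial_vF)\bmod p.
\end{equation}
Smoothness of the reduction means that $I$ has no zeros.

\begin{prop}\label{prop:geom}
Under the hypotheses of Theorem~\ref{thm:main} (resp.\ Theorem~\ref{thm:cycles}), and for $d\ge4$, the space $R_0$ contains a linearly independent Frobenius-closed family with $\rho(X)-1$ (resp.\ $\rho_m(X)-1$) members.
\end{prop}

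\begin{proof}[Deduction of Theorems \ref{thm:main} and \ref{thm:cycles}]
For $d\ge8$ we have $\frac32d\le\sigma\le vd$, and the two propositions give the bound. Smaller degrees are absorbed in the constant.
\end{proof}

\subsection{A further lemma}

\begin{lem}\label{lem:descent}
A subspace of $k^r$ which is stable under $(w_i)\mapsto(w_i^p)$ is spanned by vectors in $\F_p^r$.
\end{lem}

\begin{proof}
The image is a subspace of the same dimension, so it is the whole subspace. The basis in reduced echelon form is unique, hence fixed by the map.
\end{proof}

\section{A guide to the proof}

This section is only an illustration. Take the Fermat surface of degree $d$ prime to $p$. Its primitive cohomology is a sum of lines indexed by the points $a\in(0,1)^4$ with $da\in\Z^4$ and $\sum a_\nu\in\Z$. The lines of type $(1,1)$ are those with $\sum a_\nu=2$. Frobenius multiplies $a$ by $p$ modulo $1$ and preserves the span of the algebraic classes. So the orbit of an algebraic index avoids a fixed open subset of a three-dimensional torus. Each block of boundedly many digits in base $p$ then excludes a fixed proportion of the indices. There are about $\log d/\log p$ blocks, and this produces a saving of the shape stated in Theorem~\ref{thm:main}.

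A general surface has no such indices. In place of the set of indices known up to a given number of digits, we use the spaces
\[
V_q=\Big\{\sum_iw_ic_i:\ w_i\in k[x_1^q,\dots,x_v^q]\text{ of degree }E\Big\},
\]
where $q$ runs over powers of $p$ and $E$ is a small multiple of $d$. We show that $\dim V_q$ drops by a fixed proportion whenever $q$ is multiplied by a suitable power $Q$ of $p$.

The space $V_{Qq}$ is the image under Frobenius of a similar space $U_0$ of much lower degree. If $U_0$ is appreciably smaller than $V_q$, we are done. If not, multiplication by forms hardly enlarges $U_0$, and most of its elements can be divided many times by such forms. Frobenius stretches these divisions until they reach the degrees where $R$ vanishes. Hence it kills most of $U_0$, and we are done again.

\section{From line bundles to linear forms}\label{sec:lines}

We prove Proposition~\ref{prop:geom} for surfaces. Let $\X\subset\Pb^3_W$ be the surface $F=0$, let $\X_n$ be its reduction modulo $p^n$, and put $Y=\X_1$. Recall that $H^1(Y,\Oc(e))=0$ for every $e\in\Z$. We write $\Omega=\Omega^1_{Y/k}$.

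\begin{lem}\label{lem:R}
We have $H^0(Y,\Omega)=0$. There is an $S$-linear surjection $\bigoplus_eH^1(Y,\Omega(e))\to\bigoplus_eR_e$ whose kernel is a line in degree $0$.
\end{lem}

\begin{proof}
Put $\Omega'=\Omega^1_{\Pb^3}|_Y$, and consider the exact sequences on $Y$
\[
0\to\Oc(e-d)\to\Omega'(e)\to\Omega(e)\to0,\qquad
0\to\Omega'(e)\to\Oc(e-1)^4\to\Oc(e)\to0.
\]
The second shows that $H^0(\Omega')=0$, that $H^1(\Omega'(e))$ is $k$ for $e=0$ and zero otherwise, and that $H^2(\Omega'(e))$ injects into $H^2(\Oc(e-1))^4$. The first then gives $H^0(\Omega)=0$. It also gives a map $H^1(\Omega(e))\to H^2(\Oc(e-d))$ with kernel $H^1(\Omega'(e))$, whose image is the common kernel of the four partial derivatives of $F$. By Serre duality $H^2(\Oc(e-d))=(S/F)^*_{\sigma-e}$, so this image is $R_e$.
\end{proof}

The next lemma is known; see \cite{Ra,EJ}. We include the short proof.

\begin{lem}\label{lem:pic}
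The group $\Pic\X$ is free of rank $\rho(X)$, and it injects into $\Pic Y$ with torsion-free cokernel.
\end{lem}

\begin{proof}
The geometric Picard group of $X$ is free and injects into $\ell$-adic cohomology for $\ell\ne p$. The absolute Galois group of $W[1/p]$ acts trivially on this cohomology, by smooth and proper base change. Since $X$ has a rational point by Hensel's lemma, all geometric line bundles are defined over $W[1/p]$. They extend uniquely to $\X$, which is regular and has an integral special fibre. This proves the first claim.

As $p$ is odd, $a\mapsto\exp(pa)$ identifies $\Oc_{\X_{n-1}}$ with the kernel of $\Oc^*_{\X_n}\to\Oc_Y^*$. Since $H^1(\Oc_{\X_{n-1}})=0$, we get compatible exact sequences
\[
0\to\Pic\X_n\to\Pic Y\to H^2(\X,\Oc)/p^{n-1}.
\]
In the limit, Grothendieck's existence theorem shows that $\Pic\X$ is the kernel of a homomorphism from $\Pic Y$ to the free $W$-module $H^2(\X,\Oc)$.
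\end{proof}

For a line bundle $\Lc$ on $\X$ with transition functions $g_{ab}$, let $c(\Lc)\in H^1(Y,\Omega)$ be the class of the cocycle $\dlog g_{ab}$.

\begin{lem}\label{lem:frob}
Let $\Lc_i\in\Pic\X$ and $w_i\in S_e$, with $e\ge0$. If $\sum w_ic(\Lc_i)=0$ in $H^1(Y,\Omega(e))$, then $\sum w_i^pc(\Lc_i)=0$ in $H^1(Y,\Omega(pe))$.
\end{lem}

\begin{proof}
Cover $\X_2$ by affine open sets $U_a$ which trivialize the $\Lc_i$, and let $g^i_{ab}$ be the transition functions. On each $U_a$ choose a lift $f\mapsto f^p+p\,\delta_a(f)$ of the absolute Frobenius. As in \cite[\S2]{DI}, there are $p$-linear maps $\zeta_a:\Omega\to\Omega$ on $U_a$ and $h_{ab}:\Omega\to\Oc_Y$ on $U_a\cap U_b$, determined by
\[
\zeta_a(\dd f)=f^{p-1}\dd f+\dd\delta_a(f),\qquad h_{ab}(\dd f)=\delta_a(f)-\delta_b(f).
\]
They satisfy $\zeta_a-\zeta_b=\dd\circ h_{ab}$ and $h_{ac}=h_{ab}+h_{bc}$. For a unit $g$ on $\X_2$ put $\lambda_a(g)=\delta_a(g)/g^p\in\Oc_Y$. Then $\lambda_a$ turns products into sums, and
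\begin{equation}\label{eq:lambda}
\zeta_a(\dlog g)=\dlog g+\dd\lambda_a(g),\qquad \lambda_a(g)-\lambda_b(g)=h_{ab}(\dlog g).
\end{equation}
By $p$-linearity, $\zeta_a$ and $h_{ab}$ extend to maps from $\Omega(e)$ to $\Omega(pe)$ and to $\Oc(pe)$ respectively. Likewise $\dd$ extends to $\Oc(pe)\to\Omega(pe)$, by treating $p$-th powers of sections of $\Oc(e)$ as constants.

By hypothesis, $\sum_iw_i\dlog g^i_{ab}=\eta_b-\eta_a$ for some sections $\eta_a$ of $\Omega(e)$ on $U_a$. Put
\[
\mu_{ab}=\sum_iw_i^p\lambda_a(g^i_{ab}),\qquad \nu_{ab}=h_{ab}(\eta_b)-\mu_{ab}.
\]
The relation $g^i_{ab}g^i_{bc}=g^i_{ac}$ and the second identity in \eqref{eq:lambda} give
\[
\mu_{ab}+\mu_{bc}-\mu_{ac}=-h_{ab}(\eta_c-\eta_b).
\]
Hence $\nu_{ab}+\nu_{bc}-\nu_{ac}=0$. Since $H^1(Y,\Oc(pe))=0$, we may write $\nu_{ab}=\nu_b-\nu_a$. The first identity in \eqref{eq:lambda} now yields
\begin{equation}\label{eq:cob}
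\sum_iw_i^p\dlog g^i_{ab}=\zeta_a(\eta_b-\eta_a)-\dd\mu_{ab}
=\big(\zeta_b(\eta_b)+\dd\nu_b\big)-\big(\zeta_a(\eta_a)+\dd\nu_a\big),
\end{equation}
which is a coboundary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:geom} for surfaces]
Let $\Lc_1,\dots,\Lc_\rho$ be a basis of $\Pic\X$. We claim that the $c(\Lc_i)$ are linearly independent over $k$. Otherwise, by Lemma~\ref{lem:frob} with $e=0$ and Lemma~\ref{lem:descent}, there is $\Lc\notin p\Pic\X$ with $c(\Lc)=0$.

Apply the preceding proof to this single bundle, with $w=1$. By \eqref{eq:cob} the forms $\zeta_a(\eta_a)+\dd\nu_a-\eta_a$ glue to a global $1$-form, which is zero by Lemma~\ref{lem:R}. Now $\zeta_a$ takes values in closed forms and is a right inverse of the Cartier operator. So $\eta_a$ is closed and fixed by the Cartier operator. By Cartier's theorem \cite[Ch.\ 0, \S2.1]{Il}, after refining the cover we have $\eta_a=\dlog f_a$ for units $f_a$ on $Y$. Then $g_{ab}f_a/f_b$ has zero differential, so it is a $p$-th power. Thus $\Lc|_Y\in p\Pic Y$, which contradicts Lemma~\ref{lem:pic}.

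By Lemma~\ref{lem:R}, the images of the $c(\Lc_i)$ in $R_0$ span a space of dimension at least $\rho-1$. They form a Frobenius-closed family by Lemma~\ref{lem:frob}, because the map of Lemma~\ref{lem:R} is bijective in positive degrees. It remains to choose a subfamily.
\end{proof}

\section{Division and multiplication in the dual module}

We return to general $v,d,\sigma,I$. Let $K,L\ge1$, and let $y_1,\dots,y_v$ be a basis of the span of $x_1^K,\dots,x_v^K$. Write $\epsilon_\nu$ for the standard basis of $\Z^v$. A \emph{chain of length $L$} for $y$ in $R_e$ is a family $u_\alpha\in R_e$, indexed by the $\alpha\in\Z_{\ge0}^v$ with $|\alpha|=L$, such that
\begin{equation}\label{eq:chain}
y_\mu u_{\beta+\epsilon_\nu}=y_\nu u_{\beta+\epsilon_\mu}\qquad(|\beta|=L-1,\ 1\le\mu,\nu\le v).
\end{equation}

\begin{lem}\label{lem:chain}
If $\sigma-e\ge d+(v-1)(K-1)$, then every such chain has the form $u_\alpha=y^\alpha z$ with $z\in R_{e-LK}$.
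\end{lem}

\begin{proof}
A monomial of degree at least $LK+(v-1)(K-1)$ is divisible by a product of $L$ of the $x_\nu^K$. Therefore
\begin{equation}\label{eq:span}
S_{j+LK}=\sum_{|\alpha|=L}y^\alpha S_j\qquad\text{for } j\ge(v-1)(K-1).
\end{equation}
Put $n=\sigma-e$, and define $z\in S^*_{n+LK}$ by $z(\sum y^\alpha s_\alpha)=\sum u_\alpha(s_\alpha)$ for $s_\alpha\in S_n$. Over $k[y]$ the relations among the $y^\alpha$ are generated by $y_\mu y^{\beta+\epsilon_\nu}=y_\nu y^{\beta+\epsilon_\mu}$. The same holds over $S$, which is free over $k[y]$. So $z$ is well defined by \eqref{eq:chain}, and $y^\alpha z=u_\alpha$.

Let $G\in I$ be a generator, of degree $g\le d$. For $s\in S_{n-g}$ we have $z(y^\alpha Gs)=u_\alpha(Gs)=0$. By \eqref{eq:span} with $j=n-g$, the form $z$ vanishes on all multiples of $G$. Hence $z\in R_{e-LK}$.
\end{proof}

We next recall Green's theorem, which holds over any infinite field \cite{Gr}, \cite[Thm.\ 4.2.12]{BH}. Let $P$ be a polynomial ring, let $b\ge1$, and let $V\subset P_b$ have codimension $h=\sum_{j=1}^b\binom{k_j}{j}$, where $k_b>\dots>k_1\ge0$. Then, for a general linear form $y$,
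\begin{equation}\label{eq:green}
\codim(V+yP_{b-1})\le\sum_{j=1}^b\binom{k_j-1}{j},
\end{equation}
with the convention $\binom aj=0$ for $a<j$.

\begin{lem}\label{lem:green}
Let $\kappa,B\ge1$ and $n\ge(B+v)\kappa$, and let $U\subset S_n^*$ be a subspace. For a general $y$ in the span of $x_1^\kappa,\dots,x_v^\kappa$, the kernel of $y$ on $U$ has dimension at most $\sqrt{v/B}\,\dim U$.
\end{lem}

\begin{proof}
We first simplify \eqref{eq:green} when $P$ has $v$ variables. The numbers $k_j-j$ are non-decreasing in $j$. They are less than $v$, because $h\le\dim P_b$. Hence the terms $t_j=\binom{k_j}{j}$ are non-decreasing, and $\binom{k_j-1}{j}\le t_j\,v/(j+v)$. By Chebyshev's sum inequality, the right side of \eqref{eq:green} is at most
\begin{equation}\label{eq:green2}
\frac hb\sum_{j=1}^b\frac v{j+v}\le\frac{hv}b\log\Big(1+\frac bv\Big)\le h\sqrt{v/b}.
\end{equation}

Now let $V\subset S_n$ be the annihilator of $U$. The kernel of $y$ on $U$ has dimension $\codim(V+yS_{n-\kappa})$. Take $P=k[x_1^\kappa,\dots,x_v^\kappa]$, with its variables in degree one. Then $S_n=\bigoplus_\alpha x^\alpha P_{b_\alpha}$, where $0\le\alpha_\nu<\kappa$ and $b_\alpha=(n-|\alpha|)/\kappa$ is an integer, necessarily at least $B$.

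Order the summands, and let $V_\alpha\subset P_{b_\alpha}$ be the graded pieces of $V$ for the resulting filtration. Then $\dim U=\sum\codim V_\alpha$. The corresponding piece of $V+yS_{n-\kappa}$ contains $V_\alpha+yP_{b_\alpha-1}$. We conclude by summing \eqref{eq:green2} over $\alpha$.
\end{proof}

\section{Proof of the main theorem}

It remains to prove Proposition~\ref{prop:alg}. Let $c_1,\dots,c_r$ be linearly independent and Frobenius-closed. Define the following constants, which depend only on $v$:
\[
L=8v^2,\qquad N=\binom{L+v-1}{v-1},\qquad \gamma=\frac1{4N},\qquad \eta=\frac1{16v^2LN}.
\]
Let $Q$ be the least power of $p$ with $Q\ge\eta^{-2}$. Thus $\log Q\le C''\log p$, with $C''$ depending only on $v$.

Assume for now that $d\ge4vQ^2$. Let $J\ge0$ be the largest integer with $4vQ^{J+2}\le d$. Let $t$ be the largest multiple of $Q^J$ with $4vQ(Q-1)t\le d$, and put
\[
\kappa=(Q-1)t,\qquad K=Q\kappa,\qquad e=(L+1)t,\qquad E=Qe=e+(L+1)\kappa.
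\]
Then $d/(8v)<K\le d/(4v)$ and $E=(L+1)K/(Q-1)\le K$. Since $\sigma\ge\frac32d$, it follows that
\begin{equation}\label{eq:ranges}
\sigma-E\ge d+(v-1)K,\qquad \sigma-E+LK>vd.
\end{equation}

For a power $q$ of $p$ and a positive multiple $n$ of $q$, set
\[
V(q,n)=\Big\{\sum_iw_ic_i:\ w_i\in S_n\cap k[x_1^q,\dots,x_v^q]\Big\}\subset R_n.
\]
As the family is Frobenius-closed, the rule $\Phi(\sum w_ic_i)=\sum w_i^Qc_i$ is well defined in every positive degree. The map $\Phi$ is additive and satisfies $\Phi(wu)=w^Q\Phi(u)$. Since $k$ is perfect, it maps $V(q,n)$ onto $V(Qq,Qn)$, and it obeys the usual rank formula.

\begin{lem}\label{lem:step}
For $q=1,Q,\dots,Q^J$ we have $\dim V(Qq,E)\le(1-\gamma)\dim V(q,E)$.
\end{lem}

\begin{proof}
Put $U_j=V(q,e+j\kappa)$ for $0\le j\le L+1$, and let $D$ be the dimension of $U_{L+1}=V(q,E)$. We must bound the dimension of $\Phi(U_0)=V(Qq,E)$. We may assume that $\dim U_0>(1-\gamma)D$, since otherwise there is nothing to prove.

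Each $U_j$ lies in some $S_n^*$ with $n\ge\sigma-E\ge d\ge4vQ\kappa$. So Lemma~\ref{lem:green} applies with $B=vQ$. It gives a nonzero $y_1$ in the span of the $x_\nu^\kappa$ whose kernel on each $U_j$ has dimension at most $\eta\dim U_j$. Complete it to a basis $y_1,\dots,y_v$ of that span. Since $q$ divides $\kappa$, each $y_\nu$ maps $U_j$ into $U_{j+1}$.

In particular $\dim U_{j+1}\ge(1-\eta)\dim U_j$, whence $\dim U_j\le2D$ for all $j$. The kernel of $y_1$ on $U_j$ therefore has dimension at most $2\eta D$. We deduce that:
\begin{itemize}
\item the kernel of $y_1^L$ on $U_0$, and on $U_1$, has dimension at most $2L\eta D$;
\item $\dim U_L\le D+2\eta D$, so $y_1^LU_0$ has codimension at most $(\gamma+2(L+1)\eta)D$ in $U_L$.
\end{itemize}

Let $U'$ be the space of those $a\in U_0$ such that $y^\alpha a\in y_1^LU_0$ for all $N$ indices $\alpha$ with $|\alpha|=L$. Its codimension in $U_0$ is at most $N(\gamma+2(L+1)\eta)D$. Choose linear maps $u_\alpha:U'\to U_0$ with
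\[
y_1^Lu_\alpha(a)=y^\alpha a,\qquad u_{L\epsilon_1}(a)=a.
\]
Each difference $y_\mu u_{\beta+\epsilon_\nu}(a)-y_\nu u_{\beta+\epsilon_\mu}(a)$ lies in the kernel of $y_1^L$ on $U_1$, and there are at most $v^2N$ of them. So they all vanish on a subspace $U''\subset U'$ whose codimension in $U_0$ is at most
\[
N\big(\gamma+2(L+1)\eta+2v^2L\eta\big)D\le\big(\tfrac14+4v^2LN\eta\big)D=\tfrac12D.
\]

Let $a\in U''$. The elements $\Phi(u_\alpha(a))$ form a chain of length $L$ in $R_E$ for $y_1^Q,\dots,y_v^Q$, which is a basis of the span of the $x_\nu^K$. By the first inequality in \eqref{eq:ranges} and Lemma~\ref{lem:chain}, the chain comes from an element of $R_{E-LK}$. This space is zero, by the second inequality and \eqref{eq:socle}. Hence $\Phi(a)=0$. So $\Phi$ kills $U''$, and $\dim\Phi(U_0)\le D/2\le(1-\gamma)D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alg}]
Suppose first that $d\ge4vQ^2$. Since $\sigma>v(E-1)$, every monomial of degree $\sigma$ is divisible by some $x_\nu^E$. Thus $c\mapsto(x_1^Ec,\dots,x_v^Ec)$ is injective on $R_0$. As $Q^{J+1}$ divides $E$, this map sends the span of the $c_i$ into $V(Q^{J+1},E)^v$. Lemma~\ref{lem:step} gives
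\[
r\le v(1-\gamma)^{J+1}\dim V(1,E)\le v(1-\gamma)^{J+1}(vd+1)^{v-1}.
\]
By the choice of $J$ we have $Q^{J+4}\ge4vQ^{J+3}>d$, and so
\[
r\le v\exp(3\gamma)\,(vd+1)^{v-1}\,d^{-\gamma/\log Q}.
\]
If instead $d<4vQ^2\le Q^3$, the same inequality follows from $r\le\dim S_\sigma$. This proves the proposition, with $\delta'=\gamma/C''$.
\end{proof}

Together with Section~\ref{sec:lines}, this completes the proof of Theorem~\ref{thm:main}.

\section{Proofs of the other statements}

\begin{proof}[Proof of Theorem \ref{thm:max}]
We keep the notation of Section~\ref{sec:lines}. By Lemma~\ref{lem:R} and Serre duality, $H^0(Y,\Omega)=H^2(Y,\Omega)=0$. Euler characteristics are constant in flat families, so $\dim R_0=h^{1,1}(X)-1$. Suppose that $\rho(X)=h^{1,1}(X)$. Then Proposition~\ref{prop:geom} provides a Frobenius-closed basis $c_1,\dots,c_r$ of $R_0$.

As $(S/I)_\sigma\ne0$, we have $R_1\ne0$. Serre duality between $H^1(\Omega(1))$ and $H^1(\Omega(-1))$ then gives $R_{-1}\ne0$. Let $L\ge1$ be the largest integer with $R_{-L}\ne0$, and take a nonzero $z\in R_{-L}$. The elements
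\[
x^\alpha z=\sum_ia_{\alpha i}c_i\qquad(|\alpha|=L)
\]
are not all zero, and they form a chain for $x_1,\dots,x_4$. Since the basis is Frobenius-closed, the elements $\sum_ia_{\alpha i}^pc_i$ form a chain for $x_1^p,\dots,x_4^p$, again not identically zero.

The hypothesis $d>3p$ says that $\sigma\ge d+3(p-1)$. By Lemma~\ref{lem:chain}, the last chain comes from an element of $R_{-pL}=0$. This is a contradiction.
\end{proof}

For Theorem~\ref{thm:cycles} we still have to prove Proposition~\ref{prop:geom} in higher dimension. We first recall some standard facts. Write $\varsigma$ for the Frobenius automorphism of $W$. Let $H$ be the de Rham cohomology of $\Pb^{2m+1}\setminus X$ in degree $2m+1$, over $W[1/p]$, and put
\[
\omega=\sum_\nu(-1)^\nu x_\nu\,\dd x_1\wedge\dots\wedge\widehat{\dd x_\nu}\wedge\dots\wedge\dd x_v.
\]
For $j\ge1$ and a form $A\in W[x]$ of degree $jd-v$, let $[A]_j\in H$ be the class of $(j-1)!\,A\omega/F^j$. We call $j$ its \emph{level}.

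\begin{enumerate}
\item The residue map identifies $H$ with the primitive part of $H^{2m}_{\rm dR}(X)$. The $[A]_j$ span $H$, and those of level at most $m$ have residues in the step $\mathrm{Fil}^{m+1}$ of the Hodge filtration \cite{Gri}. Moreover
\begin{equation}\label{eq:reduce}
[A\,\partial_\nu F]_{j+1}=[\partial_\nu A]_j,\qquad [AF]_{j+1}=j[A]_j.
\end{equation}
\item The space $H$ is also the Monsky--Washnitzer cohomology of the complement modulo $p$. Its Frobenius $\phi$ is induced by $\varsigma$ and $x_\nu\mapsto x_\nu^p$, and $\Res\circ\,\phi=p\,\phi_{\rm cr}\circ\Res$, where $\phi_{\rm cr}$ is the crystalline Frobenius; see \cite[\S\S2--3]{AKR}. The trace $\Cc$ of this lift of Frobenius acts on $H$ as $p^{2m+1}\phi^{-1}$; see \cite{vdP}.
\item The de Rham class $z$ of a cycle of dimension $m$ defined over $W[1/p]$ lies in $\mathrm{Fil}^m$ and satisfies $\phi_{\rm cr}z=p^mz$; see \cite{GM}. The cup product satisfies $\langle\phi_{\rm cr}a,\phi_{\rm cr}b\rangle=p^{2m}\langle a,b\rangle^\varsigma$.
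\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:geom} in general]
Let $\Gamma\subset H$ be the $W$-span of all the $[A]_j$. By \eqref{eq:socle} and Nakayama's lemma, every $A$ of large degree lies in the ideal of $W[x]$ generated by $F$ and its partial derivatives. So \eqref{eq:reduce} shows that $\Gamma$ is finitely generated.

As in Lemma~\ref{lem:pic}, the Galois group of $W[1/p]$ acts trivially on the classes of geometric cycles. Taking traces, we see that these classes are rational multiples of classes of cycles over $W[1/p]$. Each of them defines a linear form $\tau(\xi)=\langle\Res\xi,z\rangle$ on $H$, and these forms span a $\Q_p$-space of dimension $r=\rho_m(X)-1$. By the facts above, every $\tau$ in this space satisfies
\begin{equation}\label{eq:tate}
\tau([A]_j)=0\quad(j\le m),\qquad \tau(\Cc\xi)^\varsigma=p^m\tau(\xi).
\end{equation}
Let $\Lambda$ be the $\Z_p$-lattice, of rank $r$, of those $\tau$ with $\tau(\Gamma)\subset W$. For $\tau\in\Lambda$ define $c_\tau\in S_\sigma^*$ by $c_\tau(A)=\tau([A]_{m+1})\bmod p$. By \eqref{eq:reduce} and \eqref{eq:tate}, $c_\tau\in R_0$.

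We now compute $\Cc$. Write $F^p=F^\varsigma(x_1^p,\dots,x_v^p)-pG$. Let $T$ be the $\varsigma^{-1}$-linear map on $W[x]$ which sends $x^\alpha$ to $x^\beta$ if $\alpha_\nu+1=p(\beta_\nu+1)$ for all $\nu$, and to zero if there is no such $\beta$. Then $\Cc$ sends $A\omega/F^\varsigma(x^p)^i$ to $T(A)\omega/F^i$. Put $b=\lceil j/p\rceil$, and expand $F^{-j}=F^{pb-j}(F^\varsigma(x^p)-pG)^{-b}$ in powers of $pG$. As in \cite[\S3]{BV}, we obtain
\begin{equation}\label{eq:cartier}
\Cc[A]_j=\sum_{s\ge0}\frac{(j-1)!}{(b-1)!}\,\frac{p^s}{s!}\,\big[T(AF^{pb-j}G^s)\big]_{b+s}.
\end{equation}
The passage to cohomology may be done term by term. Indeed, the valuations of the coefficients grow linearly in $s$, and the relations \eqref{eq:reduce} have integral primitives, so the primitives add up to an overconvergent form.

The coefficient in \eqref{eq:cartier} has valuation at least $b-1+s-\operatorname{ord}_p(s!)$. This is $b+s-1$ if $s<p$, and it is at least $p-1\ge m+1$ if $s\ge p$. So the term of level $m+1$ is divisible by $p^m$, and all terms of higher level are divisible by $p^{m+1}$. Applying $\tau$ and using \eqref{eq:tate}, we draw two conclusions.

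First, if $c_\tau=0$, then $\tau([A]_j)\equiv0\pmod p$ for all $j$ and $A$, that is, $\tau\in p\Lambda$. Hence a basis of $\Lambda$ gives elements $c_1,\dots,c_r\in R_0$ which are linearly independent over $\F_p$.

Second, taking $j=m+1$, so that $b=1$, we find
\[
c_\tau(A)=c_\tau\big(T(AB)\big)^p,\qquad\text{where } B=F^{p-m-1}G^m.
\]
Modulo $p$ we have $T(w^pf)=wT(f)$. Thus, for $e\ge0$, $w_i\in S_e$ and $A\in S_{\sigma-pe}$,
\[
\Big(\sum_iw_i^pc_i\Big)(A)=\sum_ic_i\big(w_iT(AB)\big)^p=\Big(\Big(\sum_iw_ic_i\Big)\big(T(AB)\big)\Big)^p.
\]
For $e\ge1$ this shows that the family is Frobenius-closed. For $e=0$ it shows, by Lemma~\ref{lem:descent}, that the family is linearly independent over $k$.
\end{proof}

This completes the proof of Theorem~\ref{thm:cycles}.

\end{document}
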